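\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\pf}[1]{\noindent{\bf Proof of #1:} }
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\Zm}{{\mathbb Z}}
\newcommand{\Em}{{\mathbb E}}
\newcommand{\Pm}{{\mathbb P}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\var}{\mathop{\rm var}\nolimits}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Power savings in the variance of solutions of a random Hamilton-Jacobi equation}
\author{Claude}
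\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the fluctuations of the value function of an optimal control problem in an i.i.d.\ potential, in dimension $d\ge2$. For two-valued potentials, Matic and Nolen showed that the variance at time $t$ is $O(t/\log t)$. We improve this to $O(t^{1-2\theta})$, with $\theta=\theta(d)>0$, for every convex superlinear kinetic cost and every payoff of at most linear growth. The bias obeys the same estimate, so homogenization takes place at rate $\epsilon^{1/2+\theta}$. For almost every linear payoff the variance is $O(t^{2/3}\log^3t)$. For general bounded potentials one further term appears, and we show that it is sharp. No regularity of the effective Hamiltonian is assumed.
\end{abstract}

\section{Introduction}

This paper concerns the value function
\be
u(t,x,\omega)=\sup_{\gamma}\big\{g(\gamma(t))-\cL(\gamma)\big\},\qquad
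\cL(\gamma)=\int_0^tK(\gamma'(s))+V(\gamma(s),\omega)\,ds,
\ee
where $d\ge2$ and $\gamma:[0,t]\to\Rm^d$ ranges over Lipschitz paths with $\gamma(0)=x$. It is the control representation of the solution of $u_t=K^*(Du)-V(x,\omega)$ with initial data $g$. When $g(y)=\epsilon^{-1}g_0(\epsilon y)$ with $g_0$ Lipschitz, the function $w^\epsilon(t,x)=\epsilon u(t/\epsilon,x/\epsilon)$ converges as $\epsilon\to0$ to the solution $\bar w$ of a deterministic equation $\bar w_t=\bar H(D\bar w)$; see \cite{RT,Soug}. We estimate the distance between $u$ and the corresponding homogenized value function $\bar u$, which is written out in (\ref{bar}).

Our assumptions are as follows. The function $K:\Rm^d\to[0,\infty)$ is convex, $K(0)=0$, and $K(v)/|v|\to\infty$ as $|v|\to\infty$. The potential equals $\omega_k$ on the cube $Q_k=k+[0,1)^d$, where the $\omega_k$, $k\in\Zm^d$, are i.i.d.\ with values in $[a,b]$ and $a$ is the bottom of their support. The payoff $g:\Rm^d\to\Rm\cup\{-\infty\}$ is finite at $x$, and
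\be\label{growth}
g(y)\le g(x)+C_1(1+|y-x|),\qquad y\in\Rm^d.
\ee
The distance that a path must travel to find a good place to wait is measured by
\[
r(t)=\inf\{r\ge1:\ r^d\,\Pm(\omega_0\le a+r/t)\ge1\}.
\]
If $\Pm(\omega_0=a)>0$, then $r(t)$ is bounded. This covers the two-valued potentials for which Matic and Nolen \cite{MN} proved that $\var u\le Ct/\log t$. (For $d=2$ they also need a non-degeneracy condition on $K$.) Our main result replaces the logarithm by a power.

\begin{theorem}\label{main}
There is $\theta>0$, depending only on $d$, and $C$, depending only on $d$, $K$, $C_1$ and $b-a$, such that
\be\label{mainbound}
\var u(t,x)\le\Em|u(t,x)-\bar u(t,x)|^2\le C\big(t^{1-2\theta}+r(t)^2\big),\qquad t\ge2.
\ee
\end{theorem}

For two-valued potentials this gives $\var u\le Ct^{1-2\theta}$ and $\|w^\epsilon(1,x)-\bar w(1,x)\|_{2}\le C\epsilon^{1/2+\theta}$. For other laws the second term is needed.

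\begin{theorem}\label{sharp}
Suppose that $\Pm(\omega_0\le a+s)\asymp s^\kappa$ as $s\downarrow0$, where $\kappa>0$. If $g=0$, then $\var u(t,0)\asymp r(t)^2\asymp t^{2\kappa/(\kappa+d)}$ as $t\to\infty$.
\end{theorem}

For these laws, therefore, the variance is sublinear for every payoff if and only if $\kappa<d$. Moreover, (\ref{mainbound}) has the optimal order whenever $2\kappa/(\kappa+d)\ge1-2\theta$.

For linear payoffs we reach the exponent $2/3$, which is the conjectured value for non-degenerate planar models.

\begin{theorem}\label{linear}
For Lebesgue almost every $\eta\in\Rm^d$ there is $C$, depending on $\eta$, $K$ and the law of $\omega$, such that for $g(y)=\eta\cdot y$,
\[
\Em|u(t,0)-\bar u(t,0)|^2\le C\big(t^{2/3}\log^3t+r(t)^2\big),\qquad t\ge2.
\]
This holds without the term $r(t)^2$ at every $\eta$ where $\bar H$ is twice differentiable and $\bar H(\eta)>\min\bar H$.
\end{theorem}

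For two-valued potentials one would like the bound $t^{2/3+o(1)}$ for every payoff. We do not prove this: our $\theta$ is very small, and Theorem \ref{linear} omits a null set of slopes.

The bound of \cite{MN} adapts the method of Benjamini, Kalai and Schramm \cite{BKS}, who improved Kesten's linear bound \cite{Kes} for first passage percolation. Armstrong, Cardaliaguet and Souganidis \cite{ACS} proved algebraic rates of homogenization. They also showed that on the flat spot of $\bar H$ the rate is governed by the extreme values of the potential, which is the mechanism behind Theorem \ref{sharp}.

A power saving for rotationally invariant first passage percolation is due to Basu, Sidoravicius and Sly \cite{BSS} in the plane, and to Armstrong and Bou-Rabee \cite{AB} in every dimension. The latter also report one for lattice models, in directions where the limit shape satisfies a non-degenerate $C^{2,\alpha}$ condition. From these works we take the plan of an induction on scales that controls fluctuation and bias together, through a comparison with independent slabs. Their arguments use the curvature of the limit shape, which is not available here.

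Two devices replace curvature in the proof of Theorem \ref{main}. First, the induction hypothesis contains a small power of the volume of a Macbeath region \cite{Mac} of the limit shape. This makes directions near its edges negligible. Second, the gain over the Efron-Stein inequality comes from exchanging the middle parts of two optimal paths (Proposition \ref{chain}), and not from hypercontractivity. The bias is handled by a doubling argument in the spirit of Alexander \cite{Alex} and Burago \cite{Bur}.

Theorem \ref{linear} rests on a coupling for two competing sources (Lemma \ref{two}). Spece \cite{Spece} describes an unrefereed draft, \emph{Two sources and the fluctuation scale in planar first-passage percolation}, which states the bound $n^{2/3}$ for isotropic planar metrics. We have not seen its proof, and we claim no priority for the use of two sources.

Section \ref{sec:paths} reduces the control problem to a family of passage times. Section \ref{sec:main} proves Theorem \ref{main}, using estimates that are established in Section \ref{sec:tech}. Theorem \ref{linear} is proved in Section \ref{sec:linear}. The appendix contains a preliminary concentration bound and the proof of Theorem \ref{sharp}.

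\section{Properties of optimizing paths}\label{sec:paths}

Subtracting a constant from $V$, we assume from now on that $a=0$. We write $B_r$ for the closed ball of radius $r$ about the origin.

\subsection*{Passage times}

For $\mu>0$, the $\mu$-cost of a path of duration $s$ is $\cL(\gamma)+\mu s$. Let $T_\mu(x,y)$ be the infimum of the $\mu$-costs of paths from $x$ to $y$, of any duration. It satisfies the triangle inequality. If $\mu\le\mu_0$, a fixed constant, then $T_\mu(x,y)\le C_0|y-x|$, and every path has $\mu$-cost at least $c\mu$ times its length. A \emph{near-geodesic} is a path whose $\mu$-cost is at most $T_\mu(x,y)+1$. Its subpaths are again near-geodesics.

By subadditivity, $\nu_\mu(z)=\lim_n\Em T_\mu(0,nz)/n$ exists and $\Em T_\mu(x,y)\ge\nu_\mu(y-x)-C$. The function $\nu_\mu(z)$ is convex and positively homogeneous in $z$, and concave and nondecreasing in $\mu$. Put
\[
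\xi_\mu(x,y)=T_\mu(x,y)-\nu_\mu(y-x).
\]
We drop the subscript when $\mu$ is fixed. The following bound is of a classical type. We prove it in the appendix because we need constants that are uniform as $\mu\to0$.

\begin{lemma}\label{apriori}
There is $C=C(d,K,b,\mu_0)$ such that, for $0<\mu\le\mu_0$ and $s\ge\log(3+|y-x|/\mu)$,
\[
\Pm\Big(|\xi(x,y)|>C\big(\sqrt{s\,\nu(y-x)}+s\big)\Big)\le e^{-s}.
\]
\end{lemma}

We will twice use the Hobby-Rice theorem \cite{HR}: a Lipschitz path in $\Rm^d$ can be cut into at most $d+1$ subpaths, which can be sorted into two groups having the same total displacement.

\subsection*{Fixing the duration}

Let $\cL_t(x,y)$ be the infimum of $\cL$ over paths from $x$ to $y$ of duration $t$, and define
\be\label{bar}
\bar\cL(t,y)=\sup_{\mu>0}\{\nu_\mu(y)-\mu t\},\qquad \bar u(t,x)=\sup_y\{g(x+y)-\bar\cL(t,y)\}.
\ee
By Jensen's inequality and convex duality, both $\cL_t(x,x+y)$ and $\bar\cL(t,y)$ lie between $tK(y/t)$ and $tK(y/t)+bt$. Hence $|u-\bar u|\le bt$. Moreover, by (\ref{growth}), only displacements $|y|\le R_0t$ matter for $u$ and $\bar u$, where $R_0\ge\sqrt d$ depends on $d,K,b,C_1$. Let
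\[
W_t=1+\min_{k\in\Zm^d}\{|k|+t\omega_k\}.
\]
The definition of $r(t)$ and independence give $\Pm(W_t>Cjr(t))\le e^{-j}$ for $j\ge1$, so $\|W_t\|_2\le Cr(t)$.

\begin{lemma}\label{duration}
There are $\mu_0$ and $C$, depending on $d,K,b,R_0$, with the following property. Let $t\ge2$, $\sigma\ge1$ and $\mathcal M=t^{-1}\mathbb N\cap(0,\mu_0]$. Suppose that $|\xi_\mu|\le\sigma$ on $B_{3R_0t}\times B_{3R_0t}$ for all $\mu\in\mathcal M$. Then
\[
|\cL_t(x,x+y)-\bar\cL(t,y)|\le C(\sigma\log t+W_t),\qquad x\in Q_0,\ |y|\le R_0t.
\]
\end{lemma}

\pf{Lemma \ref{duration}}
Let $t/2\le s\le t$. A straight path of duration $s/2$ shows that $\nu_\mu(y)-\mu s<0$ when $\mu$ exceeds a constant $\mu_1$. So only $\mu\le\mu_1$ matter in $\bar\cL(s,y)$. Take $\mu_0=\mu_1+3$. Rounding upward, we find $\mu_*\in\mathcal M$ with $\mu_*\le\max\mathcal M-1$ and
\be\label{mustar}
\nu_{\mu_*}(y)-\mu_*s\ge\bar\cL(s,y)-2.
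\ee
With $s=t$ this gives $\cL_t(x,x+y)\ge\bar\cL(t,y)-\sigma-2$.

For the upper bound, put $\Psi(s,w)=\max_{\mu\in\mathcal M}\{\nu_\mu(w)-\mu s\}$ for $s\in\Rm$. Let $s\le t$, and let $x'$ and $x'+2w$ lie on the segment from $x$ to $x+y$. We claim that some path from $x'$ to $x'+w$ has duration $s_1$ and cost $\cL=c_1$ with
\be\label{halve}
c_1+\Psi(s-s_1,w)\le\Psi(s,2w)+C\sigma.
\ee
For each $\mu\in\mathcal M$ take a near-geodesic from $x'$ to $x'+w$, with duration $s_\mu$ and $\cL=c_\mu$. Then
\be\label{smu}
c_\mu+\mu(s_\mu-s/2)\le\Psi(s/2,w)+\sigma+1,\qquad \Psi(s_\mu,w)\le c_\mu+\sigma.
\ee
Suppose that $s_\mu\le s/2$ for the smallest $\mu$, or that $s_\mu\ge s/2$ for the largest. For that $\mu$ we have $\Psi(s-s_\mu,w)\le\Psi(s/2,w)+\mu(s_\mu-s/2)$, and (\ref{halve}) follows.

Otherwise two consecutive values of $\mu$ give paths, labelled $1$ and $2$, with $\lambda s_1+(1-\lambda)s_2=s/2$ for some $\lambda\in[1/2,1]$. The two values of $\mu$ differ by $1/t$, so averaging (\ref{smu}) gives $\lambda c_1+(1-\lambda)c_2\le\Psi(s/2,w)+\sigma+2$. Since $s-s_1=(2\lambda-1)s_1+2(1-\lambda)s_2$, convexity gives
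\[
\Psi(s-s_1,w)\le(2\lambda-1)c_1+2(1-\lambda)c_2+\sigma.
\]
This proves (\ref{halve}).

Start with $s\in[t/2,t]$ and apply (\ref{halve}) $O(\log t)$ times, until the remaining distance is at most $1$. Finish with a straight path of duration $1$. We obtain a path $\gamma$ from $x$ to $x+y$, of some duration $s'$, such that
\[
\cL(\gamma)+\mu(s'-s)\le\bar\cL(s,y)+C\sigma\log t\qquad\text{for all }\mu\in\mathcal M.
\]
The choice $\mu=1/t$ bounds $\cL(\gamma)$. The choice $\mu=\max\mathcal M$, together with (\ref{mustar}) and $\cL(\gamma)+\mu_*s'\ge\nu_{\mu_*}(y)-\sigma$, gives $s'\le s+C\sigma\log t$.

Now take $s=t-C'(\sigma\log t+W_t)$ with $C'$ large. If this is less than $t/2$, the lemma is trivial. If not, there is time to go to the cube that defines $W_t$, wait there, return to $x$, and follow $\gamma$. The detour costs at most $CW_t$, and $\bar\cL(s,y)\le\bar\cL(t,y)+\mu_1(t-s)$. \qed

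\section{Proof of Theorem \ref{main}}\label{sec:main}

\begin{prop}\label{metric}
There is $\theta=\theta(d)>0$ such that, given $A\ge 1$, $t\ge2$ and $1/t\le\mu\le\mu_0$, with probability at least $1-t^{-A}$,
\[
|\xi_\mu(x,y)|\le Ct^{1/2-2\theta}\qquad\text{for all }x,y\in B_{At}.
\]
Here $C$ depends only on $d,K,b,\mu_0,A$.
\end{prop}

Theorem \ref{main} follows. Indeed, we may assume that $x\in Q_0$. A union bound over $\mathcal M$ and Lemma \ref{duration} give $|u-\bar u|\le C(t^{1/2-\theta}+W_t)$ outside an event of probability $Ct^{-2}$, and $|u-\bar u|\le bt$ always. It remains to prove the proposition, for which we fix $t$ and $\mu$.

\subsection*{The induction hypothesis}

For $z\in\Rm^d$ and $\sigma>0$ let
\[
M(z,\sigma)=\{w:\ \nu(z+w)+\nu(z-w)\le2\nu(z)+\sigma\}.
\]
This symmetric convex body contains $z$ and $B_{\sigma/2C_0}$. We have $M(\lambda z,\lambda\sigma)=\lambda M(z,\sigma)$, and $M(z,\lambda\sigma)\subset\lambda M(z,\sigma)$ for $\lambda\ge1$. By the triangle inequality for $\nu$,
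\be\label{inherit}
\nu(w)+\nu(z-w)\le\nu(z)+\sigma'\quad\Longrightarrow\quad M(w,\sigma)\subset M(z,\sigma+2\sigma').
\ee
Let $N$ be a large integer depending only on $d$, and put
\[
\theta_0=(\log N)^{-1/2},\quad\chi=\tfrac12-\theta_0,\quad\beta=1/\log N,\quad\delta=e^{-10\log^2N},
\]
\[
\phi(m)=\max\{m^\chi,\ t^{\chi-0.6}m^{0.6}\}.
\]
Then $N^\beta=e$, $\delta^\beta=N^{-10}$, and $\lambda^\chi\le\phi(\lambda m)/\phi(m)\le\lambda^{0.6}$ for $\lambda\ge1$. For $B\ge1$ consider the following statement.

\begin{quote}
$\cH(B)$: For every symmetric convex body $D$ and all $m,L\ge1$, put $\sigma=BL\phi(m)|D|^\beta$. With probability at least $1-e^{-L}$, we have $|\xi(x,y)|\le\sigma$ whenever $x\in D$, $\nu(y-x)\le m$ and $M(y-x,\sigma)\subset D$.
\end{quote}

We consider only $B\ge 0.9B_0$, where $B_0=C_*\log^2t$. In the rest of this section and in Section \ref{sec:tech}, $c$ and $C$ depend only on $d$, while $O(1)$ denotes a quantity bounded in terms of $N,K,b,\mu_0$. The constant $C_*$ is chosen last, so every $O(1)$ is as small as we like compared with $B$.

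If any pair qualifies in $\cH(B)$, then $D\supset B_{\sigma/2C_0}$. This forces $|D|\ge1$ and $\sigma\ge B$, so $D$ contains a large ball. In particular its diameter, and the number of cubes meeting $2D$, are at most $C|D|$. Put $Y=L|D|^\beta$. Lemma \ref{apriori} and a union bound show that, with probability at least $1-e^{-L}$, all qualifying pairs satisfy
\be\label{crude}
|\xi(x,y)|\le O(1)\log t\,\big(\sqrt{mY}+Y\big).
\ee
Since $\sqrt m\le t^{\theta_0}\phi(m)$, it follows that $\cH(B)$ holds for some finite $B$.

\begin{prop}\label{step}
If $B\ge B_0$, then $\cH(B)$ implies $\cH(0.9B)$.
\end{prop}

Thus $\cH(B)$ holds for some $B\le B_0$. Take $D=B_{t^3}$, $m=C_0\cdot2At$ and $L=A\log t$. For large $t$ every pair in $B_{At}$ qualifies, since $\nu(w)\ge c\mu|w|$. As $3d\beta<\theta_0/4$, we obtain Proposition \ref{metric} with $\theta=\theta_0/4$.

\subsection*{Localization}

We turn to Proposition \ref{step}. Assume $\cH(B)$, fix $D,m,L$, and put $\sigma=BY\phi(m)$. We must bound $|\xi|$ by $0.9\sigma$ on the pairs with
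\be\label{target}
x\in D,\qquad\nu(y-x)\le m,\qquad M(y-x,0.9\sigma)\subset D.
\ee
If $BY\phi(m)^2>m$, then (\ref{crude}) suffices. Otherwise $B\le m^{2\theta_0}$ and $\sigma\le m^{1/2+\theta_0}$. So we may assume
\[
\sigma\ge B,\qquad m\ge B\sigma.
\]
Let $\|\cdot\|$ be the norm with unit ball $D$. Call $w$ \emph{fat} if $\delta D\subset M(w,\sigma)$, and \emph{thin} otherwise.

Fix a fat $z$ with $\nu(z)\le m$ and $M(z,0.9\sigma)\subset D$, and a subgradient $p$ of $\nu$ at $z$. Put
\[
\rho(w)=\nu(w)-p\cdot w\ge0,\qquad\cR(x,y)=T(x,y)-p\cdot(y-x).
\]
We have $\rho(z)=0$ and $\rho\le\sigma$ on $z+\delta D$. Consequently
\be\label{fat}
\rho(\lambda z+w)\le\delta^{-1}\|w\|\sigma\quad\text{if }\|w\|\le\lambda\delta,\qquad\quad|p\cdot w|\le2\delta^{-1}m\|w\|\quad\text{for all }w.
\ee
For $r\ge1$, a displacement $w$ has \emph{class $r$} if $\nu(w)+\nu(3z-w)\le\nu(3z)+r\sigma$. By (\ref{inherit}), it then satisfies
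\be\label{class}
\rho(w)\le r\sigma,\qquad\nu(w)\le3m+r\sigma,\qquad w\in M(w,r\sigma)\subset4rD.
\ee
A pair $(x,y)$ has class $r$ if $x\in r^2D$ and $y-x$ has class $r$. Put
\[
L_1=L+2\log^3N,\qquad\sigma_1=N^{-\chi}\sigma.
\]

\begin{lemma}\label{good}
Outside an event of probability $Ce^{-L_1}$ the following hold.
\begin{enumerate}
\item[(i)] If $(x,y)$ has class $r\ge N/4$, then the endpoints of any subpath of a near-geodesic from $x$ to $y$ form a pair of class $2r$.
\item[(ii)] If $(x,y)$ has class $6N$, then $|\xi(x,y)|\le C\sigma_1\log^3N$ when $\nu(y-x)\le4m/N$, and $|\xi(x,y)|\le\sigma/N^3$ when $\nu(y-x)\le2m/N^{10}$.
\item[(iii)] If $x\in N^3D$, $y-x$ is thin, $\nu(y-x)\le4m$ and $M(y-x,\sigma)\subset N^2D$, then $|\xi(x,y)|\le\sigma/N^3$.
\end{enumerate}
\end{lemma}

The next lemma is where the gain occurs.

\begin{lemma}\label{cell}
Let $\cA$ be a nonempty compact set of pairs of class $N$. Suppose that their first points lie in one translate of $\delta^3D$ and their second points in another. Outside an event of probability $e^{-L-\log^3N}$, the variable $\Phi=\min_\cA\cR$ is within $\varepsilon_N\sigma$ of its median. Here $\varepsilon_N$ depends only on $d$ and $N$, and $\varepsilon_N\to0$ as $N\to\infty$.
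\end{lemma}

Both lemmas are proved in Section \ref{sec:tech}.

\subsection*{Closing the induction}

\pf{Proposition \ref{step}}
Thin pairs in (\ref{target}) are covered by Lemma \ref{good}(iii), which does not involve $z$. The fat displacements in (\ref{target}) are covered by at most $e^{C\log^2N}$ sets $z+\delta^3D$, with $z$ as above. So it suffices to treat the pairs with $x\in D$ and $y-x\in z+\delta^3D$, outside an event of probability $e^{-L-\frac12\log^3N}$.

Choose $\mathcal N\subset\Zm^d\cap\frac12N^2D$ with at most $e^{C\log^2N}$ points and $\frac13N^2D\subset\mathcal N+\delta^3D$. For $k,k'\in\mathcal N$ let $\cA(k,k')$ consist of the pairs of class $N$ with $x\in k+\delta^3D$ and $y\in k+k'+\delta^3D$. The law of $\min_{\cA(k,k')}\cR$ does not depend on $k$. Let $\Gamma$ be the set of environments in which the conclusions of Lemma \ref{good} hold, and that of Lemma \ref{cell} holds for every nonempty $\cA(k,k')$. Its complement has probability at most $e^{-L-\frac12\log^3N}$.

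Paths can be transferred between environments in $\Gamma$, as follows. Put $s=N^{-10}$. Let $(x_i,y_i)$, $1\le i\le j\le d+1$, be pairs of class $N/2$. Suppose that $x\in D$ and $y-x-\sum_i(y_i-x_i)\in sz+2\delta^3D$. Then for all $\omega,\omega'\in\Gamma$,
\be\label{transfer}
\cR(x,y;\omega')\le\sum_i\cR(x_i,y_i;\omega)+C(\varepsilon_N+N^{-3})\sigma.
\ee
Indeed, $(x_i,y_i)$ belongs to some $\cA(k_i,k_i')$. For any $k\in\mathcal N$, the set $\cA(k,k_i')$ then contains a pair whose value of $\cR$ in $\omega'$ is at most $\cR(x_i,y_i;\omega)+2\varepsilon_N\sigma$. Place these pairs one after another between $x$ and $y$, leaving $j+1$ gaps with displacements in $sz/(j+1)+C\delta^3D$. By (\ref{fat}) and Lemma \ref{good}(ii), each gap contributes at most $2\sigma/N^3$. This proves (\ref{transfer}).

Now apply $\cH(B)$ to $(3D,2.1m,L)$. Note that $2.1^{0.6}3^{d\beta}\le1.6$, and that $M(\lambda z,1.6\sigma)\subset\lambda D$ for $1.9\le\lambda\le2.1$. Since $e^{-L}\le1/e$, there is an environment $\omega^*\in\Gamma$ with
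\[
|\cR(0,\lambda z;\omega^*)|\le1.6\sigma,\qquad1.9\le\lambda\le2.1.
\]
Let $\omega\in\Gamma$, $x\in D$ and $y-x\in z+\delta^3D$. Transferring two copies of $(x,y)$ from $\omega$ to $\omega^*$ gives
\[
-1.6\sigma\le\cR(0,(2+s)z;\omega^*)\le2\cR(x,y;\omega)+C(\varepsilon_N+N^{-3})\sigma.
\]
For the opposite bound, apply the Hobby-Rice theorem to a near-geodesic in $\omega^*$ from $0$ to $(2-2s)z$. The pieces have class $N/2$, by Lemma \ref{good}(i). Each of the two groups has displacement $(1-s)z$, and in one of them the values of $\cR$ add up to at most $0.8\sigma+1$. Transferring this group to $\omega$ gives
\[
\cR(x,y;\omega)\le0.8\sigma+1+C(\varepsilon_N+N^{-3})\sigma.
\]
Finally, $|\xi(x,y)-\cR(x,y)|\le\delta^2\sigma$ by (\ref{fat}). Hence $|\xi(x,y)|\le0.9\sigma$ when $N$ is large. \qed

\section{Proofs of the technical estimates}\label{sec:tech}

\subsection*{Proof of Lemma \ref{good}}

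Applied to a triple $(D',m',L')$, the hypothesis $\cH(B)$ gives the bound
\be\label{rescale}
\sigma'=\sigma\,\frac{L'}{L}\,\frac{\phi(m')}{\phi(m)}\Big(\frac{|D'|}{|D|}\Big)^\beta.
\ee
By (\ref{class}), it covers all pairs of class $r\ge4$ with $\nu(y-x)\le m'$, provided that $D'=r^2D$ and $\sigma'\le r\sigma$. Taking $r=6N$ and $L'=L_1\le3L\log^3N$ proves (ii).

For (i), take $m'=4rm$ and $L'=L_1+\log r$ for dyadic $r\ge N/4$. A union bound gives $|\xi|\le r^{0.8}\sigma$ on all pairs of class $r$, for all $r\ge N/4$. Consider a near-geodesic whose endpoints $(x,y)$ have class $r$. Let $r'\ge2r$ be minimal such that all its subpaths have class $r'$. If $y_1,y_2$ lie on it in this order, then
\[
\nu(y_1-x)+\nu(y_2-y_1)+\nu(y-y_2)\le\nu(y-x)+5(r')^{0.8}\sigma.
\]
So all three displacements have class $r+5(r')^{0.8}\le0.6r'$. Also $y_1\in(r^2+3r')D\subset(0.6r')^2D$. Thus all subpaths have class $0.6r'$, which forces $r'=2r$.

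For (iii), let $w=y-x$ be thin. There is a linear functional $f$ with $\sup_Df=1$ and $|f|<\delta$ on $M(w,\sigma)$. Replacing $f$ by a point of a $\delta/N^2$-net of the dual unit sphere, we get
\[
M(w,\sigma)\subset D_f:=\{v\in N^2D:\ |f(v)|\le2\delta\}.
\]
There are at most $e^{C\log^2N}$ such bodies, and $|D_f|\le C\delta N^{2d}|D|$. Since $D_f\supset2\delta D$, the set $N^3D$ is covered by $e^{C\log^2N}$ integer translates of $D_f$. Apply $\cH(B)$ to $(D_f,4m,L_1+C\log^2N)$ and its translates. By (\ref{rescale}), $\sigma'\le C\sigma N^{-10}\log^3N\le\sigma/N^3$. In particular $M(w,\sigma')\subset D_f$, and (iii) follows. \qed

\subsection*{A gain over the Efron-Stein inequality}

Let $n\le5N$, and let $\omega^1,\dots,\omega^n$ be independent copies of the environment, called \emph{layers}. Let $e\in\Zm^d$ and $(\tau\omega)_k=\omega_{k+e}$. Let $\Sigma_0,\dots,\Sigma_n\subset\Zm^d$ be invariant under translation by $e$. For a deterministic function $\Theta$, consider the minimum over \emph{chains} $x_i\in\Sigma_i$,
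\be\label{F}
F=\min\Big\{\Theta(x_0,x_n)+\sum_{i=1}^n\big(\nu(x_i-x_{i-1})+\zeta_i(x_{i-1},x_i)\big)\Big\}.
\ee
Assume that it is attained, and that for some $R>0$ and $\Lambda\le C\log^2N$ the following hold in all environments.
\begin{enumerate}
\item[(a)] $\zeta_i(x,y)\in[-R,R]$ is a nondecreasing function of the restriction of $\omega^i$ to a finite set $\cT(x,y)$, possibly empty. Moreover $\cT(x+e,y+e)=\cT(x,y)+e$ and $\zeta_i(x,y;\tau\omega^i)=\zeta_i(x+e,y+e;\omega^i)$.
\item[(b)] If $\cT(x,y)\cap\cT(x',y')\ne\emptyset$, then $\nu(y'-x)+\nu(y-x')\le\nu(y-x)+\nu(y'-x')+CR$.
\item[(c)] Applying $\tau$ to any interval of layers changes $F$ by at most $CR$.
\item[(d)] $F$ depends only on the sites in a fixed set, which is disjoint from its translate by $2^\Lambda e$.
\end{enumerate}

\begin{prop}\label{chain}
For $s\ge1$,
\[
\Pm\Big(|F-\Em F|>CsR\sqrt N\,e^{-c\log N/\log\log N}\Big)\le e^{-s}.
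\]
\end{prop}

\pf{Proposition \ref{chain}}
Normalize so that $R=1$. Let $G$ be a function obtained from $F$ by freezing all layers outside an interval of at most $k$ layers. Let $\cV(k)$ be the supremum of $\var G$ over all such $G$.

Reveal the layers of $G$ in order. The resulting martingale has increments at most $2$. By Doob's inequality, after any stopping time it moves by more than $2\cV(k)^{1/2}$ with conditional probability at most $1/4$. Hence
\be\label{JN}
\Pm\big(|G-\Em G|>j(2\cV(k)^{1/2}+2)\big)\le4^{-j},\qquad j\in\mathbb N.
\ee
We will find constants $h\in\mathbb N$ and $\varepsilon>0$ such that, with $J=4h(\Lambda+1)$,
\be\label{strict}
\cV(Jk)\le(1-\varepsilon)J\cV(k)\qquad\text{whenever }\cV(k)\ge C.
\ee
The Efron-Stein inequality always gives $\cV(Jk)\le J\cV(k)$, and $\cV(1)\le1$. So (\ref{strict}) implies $\cV(J^j)\le C(1-\varepsilon)^jJ^j$. Since $\log J\le C\log\log N$, the proposition then follows from (\ref{JN}).

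Put $v^2=\cV(k)$, and suppose that some $G$ on at most $Jk$ layers has $\var G>(1-\varepsilon)Jv^2$. Split its layers into $J$ consecutive blocks of at most $k$ layers. Let $\Em_j$ and $\Pm_j$ denote integration over block $j$ alone, and put
\[
\Delta_j=G-\Em_jG,\qquad g_j=\Em[G\mid\text{block }j]-\Em G.
\]

\emph{Step 1: most blocks contribute additively.} In the Hoeffding decomposition $G=\sum_SG_S$ over sets of blocks, we have $\sum_S|S|\,\|G_S\|_2^2=\sum_j\|\Delta_j\|_2^2\le Jv^2$. Therefore
\[
\sum_j\|\Delta_j-g_j\|_2^2=\sum_{|S|\ge2}|S|\,\|G_S\|_2^2\le2\varepsilon Jv^2,\qquad\sum_j(v^2-\|\Delta_j\|_2^2)\le\varepsilon Jv^2.
\]
So at least $J/2$ blocks satisfy
\be\label{additive}
\|\Delta_j-g_j\|_2^2\le8\varepsilon v^2,\qquad\|g_j\|_2^2\ge v^2/2.
\ee
Also $\|g_j\|_4\le Cv$, by (\ref{JN}).

For such a block, consider $\|g_j-g_j\circ\tau^{2^r}\|_2$. It is at most $C$ when $r=0$, by (c). It equals $\sqrt2\|g_j\|_2$ when $r=\Lambda$, by (d). It at most doubles when $r$ increases by one. Since $v$ is large, it lies between $\frac12\|g_j\|_2$ and $\|g_j\|_2$ for some $r$. By the choice of $J$, one value of $r$ works for $2h-1$ of these blocks, which we label
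\[
i_1<j_1<i_2<\dots<j_{h-1}<i_h.
\]
Let $G'=G\circ\tau^{2^r}$ and $g_j'=g_j\circ\tau^{2^r}$, where all unfrozen layers are translated. On the labelled blocks,
\be\label{middle}
\Em[g_jg_j']\ge v^2/4,\qquad\|g_j-g_j'\|_2^2\ge v^2/8.
\ee

\emph{Step 2: correlation forces the chains to meet.} Obtain $\tilde\omega$ from $\omega$ by resampling the blocks $j_1,\dots,j_{h-1}$. Let $\gamma$ be a minimizing chain for $G(\omega)$. Let $\gamma'$ be a minimizing chain for $G'(\tilde\omega)$, translated by $2^re$ so that it uses the weights of $\tilde\omega$. Let $I_l$ be the event that the sets $\cT$ of $\gamma$ and $\gamma'$ intersect in some layer of block $i_l$.

Write $i=i_l$ and condition on everything outside block $i$. The events $\{G(\omega)\le s\}$ and $\{G'(\tilde\omega)\le s'\}$ are decreasing. If both occur and $I_l$ does not, they occur disjointly. The van den Berg-Kesten inequality \cite{BK,AGH} bounds the probability of disjoint occurrence by the product of the probabilities, so
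\[
\Pm_i(G\le s,\ G'\le s')-\Pm_i(G\le s)\Pm_i(G'\le s')\le\Pm_i(I_l).
\]
By (\ref{JN}), the left side is also at most $Cv^4/\max(|s-\Em_iG|,|s'-\Em_iG'|)^4$. Its integral over $(s,s')$ is the conditional covariance of $G(\omega)$ and $G'(\tilde\omega)$, which is therefore at most $Cv^2\Pm_i(I_l)^{1/2}$. By (\ref{additive}), (\ref{middle}) and Markov's inequality, this covariance is at least $v^2/5$ outside an event of probability $C\varepsilon$. Outside that event, $\Pm_i(I_l)\ge c_1$, where $c_1>0$ does not depend on $h$ or $\varepsilon$. Set $h=\lceil4/c_1\rceil$.

Let $Z_j=(g_j-g_j')(\tilde\omega)-(g_j-g_j')(\omega)$, and let $\mathcal E$ be the event that $Z_{j_l}\ge c_2v$ for every $l<h$. These variables are independent and symmetric, with variance at least $v^2/4$ and fourth moment at most $Cv^4$. The Paley-Zygmund inequality gives $\Pm(\mathcal E)\ge c^h$ for a suitable $c_2>0$. As $\mathcal E$ does not depend on the blocks $i_l$,
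\be\label{many}
\sum_{l=1}^h\Pm(\mathcal E\cap I_l)\ge4\big(\Pm(\mathcal E)-C\varepsilon\big).
\ee

\emph{Step 3: on $\mathcal E$ they cannot meet twice.} Suppose that $I_l$ and $I_{l'}$ occur, with $l<l'$. Put $S=\{j_l,\dots,j_{l'-1}\}$. Obtain $\omega^S$ and $\tilde\omega^S$ by exchanging the blocks in $S$ between $\omega$ and $\tilde\omega$. Exchange also the parts of $\gamma$ and $\gamma'$ between the two layers where they meet. By (a) and (b),
\be\label{swap}
G(\omega^S)-G(\omega)+G'(\tilde\omega^S)-G'(\tilde\omega)\le C.
\ee
On the other hand, change the blocks in $S$ one at a time and use (\ref{additive}). This shows that the left side of (\ref{swap}) equals $\sum_{j\in S}Z_j$, up to an error of $L^2$ norm at most $Ch\sqrt\varepsilon\,v$. On $\mathcal E$ the sum is at least $c_2v$, and $v$ is large. Chebyshev's inequality gives $\Pm(\mathcal E\cap I_l\cap I_{l'})\le Ch^2\varepsilon$. Consequently
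\[
\sum_{l=1}^h\Pm(\mathcal E\cap I_l)\le\Pm(\mathcal E)+Ch^4\varepsilon.
\]
For small $\varepsilon$ this contradicts (\ref{many}), which proves (\ref{strict}). \qed

\subsection*{Proof of Lemma \ref{cell}}

We approximate $\Phi$ by a minimum of the form (\ref{F}).

\emph{Step 1: independent slabs.} Choose a vector of norm $\|\cdot\|=\delta^2/2$ in the kernel of $p$, and round it to $e\in\Zm^d$. Then $\delta^2/4\le\|e\|\le\delta^2$ and $p\cdot e=O(1)$. Take a linear functional $f$ with $f(e)=1$ and $\sup_Df=1/\|e\|$, and put $p'=p-(p\cdot e)f$. Then $p'\cdot e=0$, $|p'|=O(1)$, and $p-p'=O(1)$ on $N^3D$.

Let $\ell=m/N$ and $s_i=i\ell+\max_\cA p'\cdot x$. Let $n$ be the largest integer with $s_n\le\min_\cA p'\cdot y$. By (\ref{class}), $n\le5N$. By (\ref{fat}), $p'\cdot x$ and $p'\cdot y$ vary by less than $\ell/10$ over $\cA$. If $n\le0$, then $\nu(y-x)\le4\ell$ on $\cA$, and Lemma \ref{good}(ii) completes the proof. So assume $n\ge1$.

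Let $\Sigma_i$ be the set of lattice points within distance $\sqrt d$ of the hyperplane $\{p'\cdot x=s_i\}$. Let $\omega^i$ agree with $\omega$ on $\{k:s_{i-1}\le p'\cdot k<s_i\}$, and let it consist of fresh independent variables elsewhere. The $\omega^i$ are independent copies of the environment. Write $T_i$ and $\xi_i$ for the corresponding passage times and errors. We work on the event that Lemma \ref{good} holds for $\omega$ and for every $\omega^i$.

Let $(x,y)\in\Sigma_{i-1}\times\Sigma_i$ have class $3N$. We claim that
\be\label{slab}
|T(x,y)-T_i(x,y)|\le5\sigma/N^3.
\ee
Take a near-geodesic in either environment, and let $\kappa_0=\sqrt d\,|p'|$. Let $y'$ be its first point with $p'\cdot y'\ge s_i-\kappa_0$, and let $x'$ be the last earlier point with $p'\cdot x'\le s_{i-1}+\kappa_0$. Between $x'$ and $y'$ the path has the same cost in both environments. The pairs $(x,x')$ and $(y',y)$ have class $6N$, and their displacements $w$ satisfy $p\cdot w=O(1)$. So $\nu(w)\le6N\sigma+O(1)\le m/N^{10}$. Lemma \ref{good}(ii), applied in both environments, gives (\ref{slab}).

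\emph{Step 2: truncation.} Let $U_i$ be the supremum of $|\xi_i|$ over pairs of class $6N$ with $\nu(y-x)\le4\ell$. By (\ref{rescale}),
\[
\Pm(U_i>s\sigma_0)\le e^{-s}\quad\text{for }1\le s\le L_1,\qquad\text{where }\sigma_0=C\sigma_1/L.
\]
Put $R=\sigma_0\log^2N$, so that $B/N\le R\le\sigma/20$. The independent variables $X_i=U_i1_{\{R<U_i\le L_1\sigma_0\}}$ satisfy $\Em e^{X_i/2\sigma_0}\le1+1/N$. Therefore, outside an event of probability $CNe^{-L_1}$,
\be\label{remainder}
\sum_iU_i1_{\{U_i>R\}}\le C\sigma_0L_1\le C\sigma_1\log^3N.
\ee

Call a step $(x,y)$ \emph{active} if $y-x$ is fat and of class $3N$. For other steps put $\cT=\emptyset$ and $\zeta_i=0$. For an active step, let $\cT(x,y)$ index the cubes that meet
\[
\{y':\ \nu(y'-x)+\nu(y-y')\le\nu(y-x)+4R\}.
\]
Let $\zeta_i(x,y)$ be the passage time in $\omega^i$ through these cubes, minus $\nu(y-x)$, truncated to $[-R,R]$.

Let $(x,y)\in\Sigma_{i-1}\times\Sigma_i$ have class $3N$. If it is not active, it is thin, and $|\xi_i(x,y)|\le\sigma/N^3$. Suppose that it is active, and let $y'$ lie on a near-geodesic from $x$ to $y$. By Lemma \ref{good}(i) and (\ref{class}), the pairs $(x,y')$ and $(y',y)$ are among those defining $U_i$. So if $U_i\le R$, all near-geodesics stay in the cubes of $\cT(x,y)$, and $\zeta_i=\xi_i$. In every case,
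\be\label{zeta}
|\xi_i(x,y)-\zeta_i(x,y)|\le2U_i1_{\{U_i>R\}}+\sigma/N^3.
\ee

Define $F$ by (\ref{F}), with
\[
\Theta(x_0,x_n)=\min_{(x,y)\in\cA}\{\nu(x_0-x)+\nu(y-x_n)-p\cdot(y-x)\}.
\]
Call a sequence $x,x_0,\dots,x_n,y$ \emph{regular} if consecutive points form pairs of class $3N$. In every environment the minimizers of $F$ are regular. Indeed, comparison with the rounded straight line shows that their $\nu$-lengths add up to at most $\nu(y-x)+2nR+O(1)\le\nu(y-x)+N\sigma$. By Lemma \ref{good}(i), a near-geodesic for a pair in $\cA$ also gives a regular sequence, if we round its first crossings of the hyperplanes.

The first and last steps of a regular sequence have $\nu$-length at most $4\ell$, so Lemma \ref{good}(ii) applies to them. Combining this with (\ref{slab})--(\ref{zeta}), we find
\be\label{PhiF}
|\Phi-F|\le C\sigma_1\log^3N+C\sigma/N^2
\ee
outside an event of probability $CNe^{-L_1}$.

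\emph{Step 3: concentration of $F$.} If $L>N^2$, then $|F-\Em F|\le2nR\le C\sigma N^{-1}\log^2N$. Suppose that $L\le N^2$, so that $R\ge\sigma/N^3$. We check the hypotheses of Proposition \ref{chain}.

Property (a) holds by construction, and (b) follows from the triangle inequality at a point of a common cube. Property (d) holds because minimizers are regular: $F$ depends only on sites in $N^3D$, and $\|e\|\ge\delta^2/4$.

For (c), let $w$ be an active displacement. Since $w$ is fat and $\rho(w)\le3N\sigma$, we have $\rho\le\rho(w)+4N\sigma$ on $w+\delta D$. By convexity,
\[
\rho(w\pm e)\le\rho(w)+4N\delta\sigma\le\rho(w)+R.
\]
Given a minimizing chain and an interval of layers, translate by $-e$ the points between the first and the last active step in that interval. In the translated environment, only these two steps have a different cost, and the total increase is at most $6R$. The same argument applies with $e$ replaced by $-e$, which proves (c).

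Proposition \ref{chain} with $s=L_1$ now shows that, outside an event of probability $e^{-L_1}$,
\[
|F-\Em F|\le C\sigma\log^5N\,\exp\Big(\sqrt{\log N}-\frac{c\log N}{\log\log N}\Big).
\]
The coefficient of $\sigma$ tends to zero as $N\to\infty$. Together with (\ref{PhiF}), this proves the lemma. \qed

\section{Proof of Theorem \ref{linear}}\label{sec:linear}

In this section constants may depend on $\eta$, $K$ and the law of $\omega$. We have $\bar u(t,0)=t\bar H(\eta)$, where $\bar H(p)=\sup_y\{p\cdot y-\bar\cL(1,y)\}$. This function is convex and nonnegative, and $\bar H(0)=0$. By duality, $\nu_\mu$ is the support function of $\{\bar H\le\mu\}$ for every $\mu>0$.

Suppose first that $\eta$ is interior to $\{\bar H=0\}$. Then $(1+c)\eta\cdot y\le\nu_{1/t}(y)$ for all $y$. Lemma \ref{apriori} gives $u\le C\log t$ outside an event of probability $t^{-2}$, while waiting gives $u\ge-CW_t$. This proves the theorem for such $\eta$.

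The boundary of $\{\bar H=0\}$ is a null set, and $\bar H$ is twice differentiable almost everywhere by Alexandrov's theorem. So we may assume that $\mu=\bar H(\eta)>0$ and that $\bar H$ is twice differentiable at $\eta$. Let $v=D\bar H(\eta)$, and write $T=T_\mu$ and $\nu=\nu_\mu$. Then $\nu(v)=\eta\cdot v>0$. For small $q\perp v$ we have $\bar H(\eta+q)\le\mu+C|q|^2$, so convexity and $\bar H(0)=0$ give
\be\label{curv}
(\eta+q)\cdot y\le(1+C|q|^2)\nu(y),\qquad y\in\Rm^d.
\ee

\subsection*{Two sources}

\begin{lemma}\label{two}
Let $|p-\eta|\le1$, and let $\psi$ have Lipschitz constant $\alpha\le1$. Suppose that
\[
F(x)=\sup_y\{p\cdot(y-x)-\psi(y)-T(x,y)\}
\]
is integrable. Then for $x,x'\in\Zm^d$ and $0<\lambda\le c$,
\[
\Em\,e^{\lambda(F(x)-F(x'))}\le\exp\big(C(\lambda^2+\lambda\alpha)|x-x'|\big).
\]
\end{lemma}

\pf{Lemma \ref{two}}
We may take $x'=0$. Put $\Delta_x=F(x)-F(0)$, so that $|\Delta_x|\le C|x|$. Fix $s\in\Rm$ and a unit lattice vector $e$. We will construct a copy $\tilde\omega$ of the environment such that
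\be\label{couple}
\max\{\tilde F(0)+s,\tilde F(x+e)\}\ge\max\{F(0)+s,F(x)\}-\alpha1_{\{\Delta_x\ge s-C\}}-C1_{\{|\Delta_x-s|\le C\}}.
\ee
Granting this, take expectations and subtract $\Em F(0)+s$. Then multiply by $\lambda^2e^{\lambda s}$ and integrate in $s$. The result is
\[
(1-C\lambda^2-C\lambda\alpha)\,\Em e^{\lambda\Delta_x}\le\Em e^{\lambda\Delta_{x+e}}.
\]
Moving $x$ to the origin one step at a time proves the lemma.

We use the $\mu$-cost as a clock. The first source starts from $0$ at time $-s$, and the second starts from $x$ at time $p\cdot x$. The value of a path ending at $y$ is $p\cdot y-\psi(y)$ minus its arrival time.

The second source spreads freely. The first source \emph{claims} $Q_k$ at the earliest time that it can reach $\overline{Q_k}$ through cubes it has already claimed, provided that the second source has reached neither $\overline{Q_k}$ nor $\overline{Q_{k-e}}$ by then. Put $\tilde\omega_k=\omega_k$ if $Q_k$ is claimed. Put $\tilde\omega_{k+e}=\omega_k$ if neither $Q_k$ nor $Q_{k+e}$ is ever claimed. Fill all other sites with fresh variables.

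Reveal each $\omega_k$ when its cube is first claimed or reached by the second source. At that moment we already know where, if anywhere, it will be copied. No variable is copied twice, and no site is filled twice. Hence $\tilde\omega$ is i.i.d.

Suppose that $\Delta_x<s-C'$, where $C'$ is large, and take an almost optimal path for the first source. At each of its points it is ahead of the second source by at least $C'-1$; otherwise the second source could follow the rest of it. By induction, every cube that it meets is claimed. Thus $\tilde F(0)\ge F(0)$.

Now suppose that $\Delta_x\ge s-C'$, and take an almost optimal path $\gamma$ for the second source. Call $\overline{Q_k}$ \emph{blocked} if $Q_k$ or $Q_{k+e}$ is claimed. If $\gamma$ meets no blocked cube, then $\gamma+e$ has the same cost in $\tilde\omega$ as $\gamma$ has in $\omega$, and its value is smaller by at most $\alpha$.

Otherwise let $y$ be the last point of $\gamma$ in a blocked cube. The first source reaches a cube near $y$ through claimed cubes, and it does so before the second source. From there it can continue along $\gamma$ in $\omega$, or along $\gamma+e$ in $\tilde\omega$. In both environments its value is within $C$ of that of $\gamma$, or better. So $|\Delta_x-s|\le C$ and $\tilde F(0)+s\ge F(x)-C$. In each case (\ref{couple}) holds. \qed

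\subsection*{Narrowing the tube}

Let $A$ and $C_2$ be large constants, let $n$ be a large integer, and put $L=C_2\log^2n$. For dyadic $\delta\in[(L/n)^{1/3},n^{-1/5}]$, let $\cG_\delta$ be the event that
\[
(\eta+q)\cdot(y-x)-T(x,y)\le A\delta^2(n+|y-x|)
\]
for all $x\in B_{n^3}$, $y\in\Rm^d$ and $q\perp v$ with $|q|\le\delta$. Put $\pi_\delta=\Pm(\cG_\delta^c)+e^{-L}$. For the largest $\delta$, Lemma \ref{apriori} and (\ref{curv}) give $\pi_\delta\le2e^{-L}$. We show that
\be\label{recursion}
\pi_\delta\le n^{C(d)}\pi_{2\delta}.
\ee
There are at most $\log n$ steps, so this gives $\pi_\delta\le e^{-L/2}$ for every $\delta$ when $C_2$ is large. Below, $C$ does not depend on $A$.

Put $\sigma=n\delta^2$ and $p=\eta+q$, where $q\perp v$ and $|q|\le\delta$. Let $F=F(0)$ be as in Lemma \ref{two}, with $\psi=8A\delta^2\,{\rm dist}(\cdot,\mathcal Y)$, where $\mathcal Y$ is either $B_n$ or $\partial B_n$. It is integrable by Lemma \ref{apriori} and (\ref{curv}).

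On $\cG_{2\delta}$, consider a path from $0$ with value at least $-A\sigma$. Its endpoint satisfies $|y|\le4n$, and also $|y|\ge n/4$ if $\mathcal Y=\partial B_n$. Its $\mu$-cost is at most $Cn$, so it stays in $B_{Cn}$. Let $y'$ be one of its points. Apply $\cG_{2\delta}$ with slope $p$ after $y'$, and with slope $p+q'$ before $y'$. This gives $q'\cdot y'\le CA\sigma$ for all $q'\perp v$ with $|q'|\le\delta$. So the path stays in the tube of radius $W=CA\delta n$ about $\Rm v$. This use of curvature goes back to Newman and Piza \cite{NP}.

Let $F^\circ\le F$ be the supremum over paths in the tube. It equals $F$ on $\cG_{2\delta}\cap\{F>-A\sigma\}$. Choose $x\in\Zm^d$ with $|x|\le CW$ such that the tube and its translate by $x$ meet no common cube. The translate of $F$ by $x$ differs from $F(x)$ by at most $8A\delta^2|x|\le\sigma$. Apply Lemma \ref{two} with $\lambda=\sqrt{L/W}$, and use $L\le\delta^3n$. Outside an event of probability $e^{-L}$, the translate of $F$ is at least $F-\sigma'$, where $\sigma'=C\sqrt A\,\sigma$. Since $F^\circ$ is independent of its translate,
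\be\label{boost}
\big(\Pm(F\ge h)-\pi_{2\delta}\big)\,\Pm(F<h-\sigma')\le\pi_{2\delta},\qquad h\ge-A\sigma/2.
\ee

Take $\mathcal Y=B_n$ and $h=A^{2/3}\sigma$, and suppose that $\Pm(F\ge h)\ge2n^{4d}\pi_{2\delta}$. By (\ref{boost}) and a union bound, the following has probability at least $1/2$. From every lattice point of $B_{n^3}$ there is a path with displacement $w\in B_{4n}$ and $\mu$-cost at most $p\cdot w-h+\sigma'+1$. Joining $n$ such paths gives $y\in B_{5n^2}$ with
\[
p\cdot y-T(0,y)\ge n(h-\sigma'-C).
\]
But by Lemma \ref{apriori} and (\ref{curv}), with probability at least $3/4$ the left side is at most $Cn\sigma$ throughout $B_{5n^2}$. For large $A$ this is a contradiction. Hence $\Pm(F\ge h)<2n^{4d}\pi_{2\delta}$.

Take a union bound over lattice starting points in $B_{n^4}$ and over a $1/n$-net of vectors $q$. Outside an event of probability $n^{C(d)}\pi_{2\delta}$, we get $p\cdot(y-x)-T(x,y)\le h+C$ for $x\in B_{n^4/2}$ and $|y-x|\le n/2$. A near-geodesic splits into at most $C(1+|y-x|/n)$ such pieces. For large $A$ this gives the inequality in $\cG_\delta$ when $|y-x|\le n^3$. For more distant points it follows from Lemma \ref{apriori} and (\ref{curv}). This proves (\ref{recursion}).

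\subsection*{Conclusion}

Take the smallest $\delta$, so that $\sigma\le Cn^{1/3}\log^{4/3}n$. Let $n=\lceil C_3t\rceil$ with $C_3$ large. On $\cG_\delta$,
\[
u(t,0)-\mu t\le\sup_{|y|\le R_0t}\{\eta\cdot y-T(0,y)\}\le CA\sigma.
\]
For the lower bound take $q=0$ and $\mathcal Y=\partial B_n$. By Lemma \ref{apriori}, with probability at least $1/2$ the event $\cG_\delta$ occurs and $T(0,n^2v)\le n^2\eta\cdot v+Cn\log n$. Cut a near-geodesic at its successive exits from balls of radius $n$. There are at least $cn$ complete pieces, and $\cG_\delta$ controls the final incomplete one. So some complete piece, with displacement $w$, has $\mu$-cost at most $\eta\cdot w+C\log n$. It starts in $B_{Cn^2}$, and translation invariance gives $\Pm(F\ge-C\log n)\ge n^{-C}$.

By (\ref{boost}), outside an event of probability $n^{-2}$, both $F>-A\sigma$ and $\cG_{2\delta}$ hold. There is then a path from $0$ to a point $y$ with $n/4\le|y|\le4n$, whose $\mu$-cost is at most $\eta\cdot y+A\sigma\le Cn$. Since $K$ is superlinear, its duration exceeds $t$ if $C_3$ is large. Stop it at time $t$, and apply $\cG_{2\delta}$ to the remainder. This gives $u(t,0)-\mu t\ge-CA\sigma$. As $|u-\bar u|\le bt$ always, we conclude that $\Em|u-\bar u|^2\le Ct^{2/3}\log^{8/3}t$. \qed

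\section{Appendix}

\pf{Lemma \ref{apriori}}
We use an exploration martingale, as in \cite{Kes,ACS}. Start with the cube containing $x$, and let $U_j$ be the union of the cubes revealed after $j$ steps. Reveal next a cube that can be reached at least cost through $U_j$. Stop when $y\in\overline{U_j}$.

Let $\tau_j=T(x,\partial U_j)$, and let $f_j$ be the value at $U=U_j$ of the deterministic function $U\mapsto\Em T(\overline U,y)$. The sequence $\tau_j$ increases and $f_j$ decreases, both by steps of at most $C$. Every point of $U_j$ can be reached at cost $\tau_j+C$, and $T(\overline{U_j},y)$ depends only on unrevealed cubes. So the Doob martingale of $T=T(x,y)$ is within $C$ of $\tau_j+f_j$.

Sample this martingale each time $\tau_j-f_j$ has increased by at least $1$, and at the end. The sampled martingale has bounded increments. For $\lambda\ge C$, after at most $2\Em T+\lambda+C$ samples either the exploration has stopped or $\tau_j>\Em T+\lambda$. The maximal form of Azuma's inequality gives
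\be\label{azuma}
\Pm\big(|T-\Em T|>C(\sqrt{s\,\Em T}+s)\big)\le e^{-s},\qquad s\ge1.
\ee

It remains to bound the bias. Put $m(z)=\Em T(0,z)$ and $s=\log(3+|z|/\mu)$. Near-geodesics from $0$ to $2z$ stay in a ball of radius $C(1+|z|)/\mu$. By (\ref{azuma}) and a union bound, there is an environment in which all pairs in this ball satisfy $|T-\Em T|\le C(\sqrt{s\,\Em T}+s)$. Apply the Hobby-Rice theorem to such a near-geodesic, and use subadditivity within each group. This gives
\[
2m(z)\le m(2z)+C\big(\sqrt{s\,m(z)}+s\big).
\]
Apply this to $2^jz$, divide by $2^{j+1}$, and sum over $j$. We get $m(z)-\nu(z)\le C(\sqrt{s\,m(z)}+s)$, and hence $m(z)-\nu(z)\le C(\sqrt{s\,\nu(z)}+s)$. With (\ref{azuma}), this proves the lemma. \qed

\pf{Theorem \ref{sharp}}
Put $r=t^{\kappa/(\kappa+d)}$, so that $r\asymp r(t)$. Travelling to the best cube and waiting gives $0\le-u\le CW_t$. This proves the upper bound. It also shows that, for each $\lambda>0$, the event $\{-u\le\lambda r\}$ has probability bounded away from zero for large $t$.

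With probability bounded away from zero, every cube meeting $B_r$ has $\omega_k\ge r/t$. A path that stays in $B_r$ then costs at least $r$.

To treat the other paths, call $k$ \emph{expensive} if $\omega_j\ge s_0$ for all $|j-k|_\infty\le1$. For small $s_0>0$ this has probability close to one, and the dependence has finite range. By the Peierls argument, with probability tending to one, at least half the cubes are expensive in every connected set of at least $cr$ cubes containing $Q_0$. (Here cubes are adjacent if their closures meet.) A path that visits an expensive cube and then leaves the surrounding block of $3^d$ cubes pays at least $\inf_v(K(v)+s_0)/|v|>0$ inside that block. The blocks have bounded overlap, so every path that leaves $B_r$ costs at least $cr$.

Thus both $\{-u\ge cr\}$ and $\{-u\le cr/2\}$ have probability bounded away from zero, and $\var u\ge c'r^2$. \qed

\end{document}
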